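\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\VV}{\mathsf{V}}

\begin{document}

\title{Exact control of semilinear heat equations\\ with a logarithmic source of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equation $\partial_t y-\Delta y+Ky\ln^p(2+|y|)=f1_\omega$ is known to be null controllable in every time when $1<p\le2$, and to lose this property when $p>2$ and $K>0$. We settle the remaining case $p>2$, $K<0$, in which uncontrolled solutions may blow up. For every $p>2$, in every dimension, in every time and from any open set $\omega$, the equation is globally approximately controllable and globally exactly controllable to bounded trajectories. Thus no logarithmic order of the source is an obstruction to controllability. The proof carries the action of the control across the domain by means of a large, rapidly oscillating solution, around which the linearized equation can be solved with a loss that is only polynomial in the logarithm of the amplitude.
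\end{abstract}

\textbf{AMS Classifications:} 35K58, 93B05, 35B44.

\textbf{Keywords:} Semilinear heat equation, Global controllability, Blow-up, Oscillating solutions.

\section{Introduction}

Let $d\ge1$, let $\Omega\subset\R^d$ be a bounded connected open set of class $C^2$, let $\omega\subset\Omega$ be a non-empty open set and let $T>0$. With $Q_T=\Omega\times(0,T)$, $q_T=\omega\times(0,T)$ and $\Sigma_T=\partial\Omega\times(0,T)$, we study the control system
\begin{equation}\label{NL}
\left\{
\begin{aligned}
&\partial_ty-\Delta y+g(y)=f1_\omega\quad\text{in }Q_T,\\
&y=0\ \text{ on }\Sigma_T,\qquad y(\cdot,0)=u_0\ \text{ in }\Omega,
\end{aligned}
\right.
\end{equation}
where $g\in C^1(\R)$, $u_0\in L^\infty(\Omega)$ and $f\in L^\infty(q_T)$. The system has a unique local bounded solution, which may blow up before time $T$. If $g(0)=0$, we call \eqref{NL} \emph{null controllable in time $T$} when every $u_0$ admits a control for which $y$ is bounded in $Q_T$ and $y(\cdot,T)=0$.

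Fern\'andez-Cara and Zuazua \cite{FCZ} proved this property for $g(r)=o(|r|\ln^{3/2}|r|)$. They also showed that it fails for the even function $g(r)=\int_0^{|r|}\ln^p(1+v)\,dv$ with $p>2$. Under growth conditions of order $\ln^{3/2}$, convergent algorithms for the controls were given by Lemoine and M\"unch \cite{LM} for $d=1$ and by Ervedoza, Lemoine and M\"unch \cite{ELM} in any dimension. Le Balc'h \cite{LB20} reached exponents $p<2$ in large time under a sign condition. For the model family
\begin{equation}\label{model}
g(r)=Kr\ln^p(2+|r|),\qquad K\in\R,\quad p>1,
\end{equation}
the state of the art is the following.

\begin{theorem}[\cite{LB26,CEM}]\label{known}
Let $\partial\Omega$ be smooth and let $g$ be given by \eqref{model}. If $p\le2$, then \eqref{NL} is null controllable in every time. If $p>2$, $K>0$ and $\Omega\setminus\overline\omega\neq\emptyset$, then it is not null controllable in every time.
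\end{theorem}

The range $p<2$ is due to Le Balc'h \cite{LB26}. The endpoint $p=2$ and the negative statement, which goes back to Ani\c ta and Tataru \cite{AT}, are proved by Chorfi, Et-Tahri and Maniar \cite{CEM}. As noted in \cite{CEM}, neither the argument of \cite{AT} nor the counterexample of \cite{FCZ} decides the case $p>2$, $K<0$. In that case the nonlinearity is a source for both signs of $y$, and the question is whether a localized control can always prevent blow-up. In one space dimension, L\"u and Wang \cite{LW} recently obtained a positive answer for the source $y^3$ with a boundary control. Their proof counts zeros, a tool which is specific to $d=1$.

In this article we answer the question for every $p>2$ and every $d\ge1$. We work under the following hypothesis.
\begin{itemize}
\item[$\mathbf{(H_p)}$] There exist $\lambda,\gamma>0$ and $\ell\in C^\infty(\R)$ such that, as $v\to+\infty$ and $|r|\to\infty$,
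$$
\frac{d^j}{dv^j}\big(\ell(v)-\lambda v^p\big)=O(v^{p-1-j})\quad\forall j\ge0,\qquad
\frac{d}{dr}\big(g(r)+r\,\ell(\ln|r|)\big)=O(|r|^{-\gamma}).
$$
\end{itemize}
It is satisfied by \eqref{model} with $K<0$ and by $g(r)=a+br-\lambda r\ln^p(1+|r|)$, and it puts no condition on $g$ on bounded sets. \emph{We prove that, under $\mathbf{(H_p)}$ with any $p>2$, the system \eqref{NL} is, in every time, globally approximately controllable in the uniform norm and globally exactly controllable to bounded trajectories} (Theorem \ref{main}). As a consequence, in the setting of Theorem \ref{known} with $\Omega\setminus\overline\omega\ne\emptyset$, the family \eqref{model} is null controllable in every time if and only if $K\le0$ or $p\le2$ (Corollary \ref{class}).

The idea is the following. Where $|y|$ is of order $e^L$, the source acts as a potential $L^p$. This potential sustains oscillations $e^L\sin\theta$ with $|\nabla\theta|\approx L^{p/2}$, whose amplitude varies much more slowly than their phase. We build such a solution, called the \emph{carrier}, in a spherical shell. Its nodal spheres travel outwards and disappear in a thin layer at the outer edge of the shell. We show that, through the carrier, a control supported in a ball can imitate any control supported in a slightly larger ball. The gain of radius does not depend on the size of the data, so finitely many steps cover any compact subset of $\Omega$.

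Several ingredients have known origins. The use of a large auxiliary trajectory is in the spirit of Coron's return method \cite{Coron}. The carrier is obtained by the averaging method for modulated wave trains \cite{Wh}, and a diffusion law for the amplitude of large oscillations also plays a key role in \cite{LW}. In the thin layer we use the device of \cite{LB26}, which reads a potential off the Carleman weight and treats the rest of the nonlinearity as a source term, as in \cite{ELM}. The new points are the use of the carrier to move the control region and the linear estimate around it.

The carrier is constructed in Section \ref{sec2}. Section \ref{sec3} solves the two linearized equations that we need. Section \ref{sec4} contains the fixed point argument and the main theorem. Sections \ref{sec5} and \ref{sec6} are devoted to comments and open questions.

\paragraph{Notations.}
We assume $\mathbf{(H_p)}$ with $p>2$ and put $G=-g$. After a parabolic rescaling, $\lambda=1$. We may also assume that $\gamma<1$ and that $\ell=0$ on $(-\infty,0]$. We fix
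$$
q>d+2,\qquad \alpha=\frac2{p+2},\qquad\beta=1-\alpha=\frac{p\alpha}2,\qquad 0<\delta<\min\Big(\frac14,\frac{p-2}6\Big).
$$
Note that $\alpha<1/2<\beta$. The parameter $s$ tends to $+\infty$, and all statements are made for $s$ large enough. Constants $C$ and $c$ are positive and independent of $s$. Exponents denoted by $C_0$ depend only on $p,\delta,d,q$. We set $\varsigma=s^{-\delta/2}$. The mean of a periodic function of $\theta$ is $\langle\cdot\rangle$, and $C^j_a$ is the space of $C^j$ functions with $u(\theta+\pi)=-u(\theta)$.

\section{An oscillating approximate solution}\label{sec2}

\subsection{Coordinates and scales}

We fix $x_0$, $R_0$ and $0<\eta\le R_0/100$ with $\overline B(x_0,R_0+\eta)\subset\Omega$. We also fix a smooth function $R:\R\to[R_0-\eta/2,R_0+\eta/2]$. Let $\varrho=|x-x_0|$ and $z=R(t)-\varrho$. In the variables $(z,t)$ and the angular variable,
$$
\partial_t-\Delta=\partial_t-\partial_z^2+\mathfrak c\,\partial_z-\varrho^{-2}\Delta_{\mathbb S},\qquad \mathfrak c=\frac{dR}{dt}+\frac{d-1}\varrho .
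$$
If $d=1$, the sphere consists of two points and $\Delta_{\mathbb S}=0$. We put $z_s=s^{1+\delta-p/2}$, which tends to $0$. On
$$
\mathcal D=\{z_s/10<z<2\eta,\ -1<t<T+1\}
$$
we have $z/\varrho\le1/40$, and we use the following powers of $z$:
$$
L_0=s\Big(\frac z{z_s}\Big)^\alpha,\qquad k_0=L_0^{p/2},\qquad\epsilon=\frac1{L_0},\qquad h=\frac{L_0}{zk_0}=s^{-\delta}\Big(\frac z{z_s}\Big)^{-2\beta},\qquad\mu=\frac{L_0}{z^2}=\epsilon h^2k_0^2 .
$$
All of them lie between $s^{-C_0}$ and $s^{C_0}$. The function $k_0$ is proportional to $z^\beta$, and $1/(zk_0)=\epsilon h$. The number $\nu_0=2k_0\,\partial_zL_0=2\alpha hk_0^2$ does not depend on $z$.

For a Banach space $E$, let $\Sy(E)$ be the class of families, indexed by $s$, of smooth maps $u:\mathcal D\to E$ such that
$$
\|(z\partial_z)^i\partial_t^ju\|_E\le C_{ij}(\ln s)^{C_{ij}}\qquad\forall i,j\ge0 .
$$
We omit $E$ when no confusion can arise. The class $\Sy$ is stable under products, under $z\partial_z$ and $\partial_t$, and under $u\mapsto z^{-j}\int_{z_s}^zv^{j-1}u(v,t)\,dv$ for real $j\ge0$. Moreover $\epsilon$, $h$ and $1/\mu$ belong to $s^{-\delta}\Sy$. Elements of $s^{-\delta}\Sy$ are $O(\varsigma)$.

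\subsection{Construction of the carrier}

Let $n\ge1$ be an integer. We regularize $e^{-L}G(e^LU)$ as
$$
\mathcal G(L,U)=U\,\ell\Big(L+\tfrac12\ln(U^2+s^{-2n})\Big).
$$
We look for $Y=e^{L(z,t)}U(\theta(z,t),z,t)$ and write $k=\theta_z$, $\nu=\theta_t$. Then
$$
(\partial_t-\Delta)Y=e^L\big(\mathcal G(L,U)+\mathcal R\big),
$$
where, $\theta$ being treated as an independent variable,
\begin{equation}\label{res}
\mathcal R=-k^2U_{\theta\theta}-\mathcal G(L,U)+\mathfrak aU_\theta-2kU_{\theta z}+\mathfrak bU+U_t-U_{zz}+(\mathfrak c-2L_z)U_z,
\end{equation}
with $\mathfrak a=\nu-2kL_z-k_z+\mathfrak ck$ and $\mathfrak b=L_t-L_z^2-L_{zz}+\mathfrak cL_z$.

\begin{prop}\label{carrier}
For every $n$ there exist $L$, $\theta$ and $U$ such that $U|_{\theta=0}=0$,
$$
\frac L{L_0}-1,\ \ \frac k{k_0}-1,\ \ \frac\nu{\nu_0}-1,\ \ \frac{z\mathfrak a}{k_0}\ \in s^{-\delta}\Sy,\qquad U-\sin\theta\in s^{-\delta}\Sy(C^3_a),\qquad\mathcal R\in s^{-n}\Sy(C^1_a).
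$$
\end{prop}

\begin{proof}
The unknown is $X=(l,\varkappa,W)\in s^{-\delta}\Sy$, where $l$ and $\varkappa$ are scalar and $W$ takes values in
$$
E_0=\{W\in C^3_a:\ W(0)=0,\ \langle W\sin\theta\rangle=0\}.
$$
We set
$$
L=L_0(1+l)^\alpha,\qquad k=L^{p/2}(1+\varkappa),\qquad U=\sin\theta+W,\qquad\theta=\nu_0t+\int_{z_s}^zk\,dz .
$$
Then $\nu-\nu_0=\int_{z_s}^zk_t\,dz\in zk_0\Sy\subset\epsilon\nu_0\Sy$ and $2kL_z=\nu_0(1+\varkappa)\,\partial_z(z+zl)$.

Call a map $\mathcal M$ on $s^{-\delta}\Sy$ \emph{small} if it takes values in $s^{-\delta}\Sy$ and if $X-\bar X\in s^{-j}\Sy$ implies $\mathcal M(X)-\mathcal M(\bar X)\in s^{-j-\delta}\Sy$. A smooth expression in $X$, its derivatives $(z\partial_z)^i\partial_t^jX$ and the above averages is small as soon as it carries a factor $\epsilon$ or $h$, or is quadratic in $X$.

The map $X\mapsto k_0^{-2}(\mathcal G(L,U)-L^pU)$ is small with values in $C^1_a$. Indeed, $U=m\sin\theta$ with $m=1+W/\sin\theta$ close to $1$ in $C^2$. Let $\Theta=\frac12\ln(m^2\sin^2\theta+s^{-2n})$, viewed as a function of $(m,\theta)$. It is $O(\ln s)$, while $\partial_m^j\Theta$ for $j\ge1$ and $\sin\theta\,\partial_\theta\partial_m^j\Theta$ for $j\ge0$ are bounded uniformly in $s$. By $\mathbf{(H_p)}$, the map $(l,m)\mapsto L_0^{1-p}\,m\sin\theta\,(\ell(L+\Theta)-L^p)\in C_a^1$ and all its derivatives with respect to $l$, $m$ and $\ln z$ are therefore $O(\ln s)$. Finally $k_0^{-2}L_0^{p-1}=\epsilon$.

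After division by $k_0^2$, each of the terms of \eqref{res} that follow $\mathcal G$ carries a factor $\epsilon$ or $h$. Hence
\begin{equation}\label{M1}
\mathcal R=-k^2(W_{\theta\theta}+W)+(k^2-L^p)U+k_0^2\mathcal M_1(X),
\end{equation}
with $\mathcal M_1$ small. Next, $\langle(k^2U_{\theta\theta}+\mathcal G(L,U)-\mathfrak bU)U_\theta\rangle=0$, because the integrand is a derivative in $\theta$. After division by $\nu_0$, all the other terms of \eqref{res} except $(\nu_0-2kL_z)U_\theta$ carry a factor $\epsilon$. Hence
\begin{equation}\label{M2}
\langle\mathcal RU_\theta\rangle=\nu_0\langle U_\theta^2\rangle\big(1-(1+\varkappa)\,\partial_z(z+zl)+\mathcal M_2(X)\big),
\end{equation}
with $\mathcal M_2$ small.

Let $\Pi$ be the orthogonal projection that removes the modes $\sin\theta$ and $\cos\theta$. The operator $\partial_\theta^2+1$ is an isomorphism from $E_0$ onto $\Pi C^1_a$. By \eqref{M1}, the equations $\langle\mathcal R\sin\theta\rangle=0$ and $\Pi\mathcal R=0$ express $\varkappa$ and $W$ as small maps of $X$. We substitute this expression of $\varkappa$ in \eqref{M2} and integrate from $z_s$. Then $\langle\mathcal RU_\theta\rangle=0$ expresses $l$ as a small map of $X$. The three equations thus take the form $X=\mathcal M(X)$ with $\mathcal M$ small.

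The $j$-th iterate $X=\mathcal M^j(0)$ satisfies $X-\mathcal M(X)\in s^{-(j+1)\delta}\Sy$. For this $X$, the quantities $\langle\mathcal R\sin\theta\rangle$, $\Pi\mathcal R$ and $\langle\mathcal RU_\theta\rangle$ belong to $s^{C_0-(j+1)\delta}\Sy$. So does $\mathcal R$, because $\langle U_\theta\cos\theta\rangle$ is close to $1/2$. We take $j$ large. Finally,
$$
\mathfrak a\langle U_\theta^2\rangle=\big\langle\big(\mathcal R+2kW_{\theta z}-W_t+W_{zz}-(\mathfrak c-2L_z)W_z\big)U_\theta\big\rangle\in s^{-\delta}k_0z^{-1}\Sy .\qedhere
$$
\end{proof}

From now on $Y$ is the carrier given by Proposition \ref{carrier}, and $V=\partial_U\mathcal G(L,U)$.

\section{Solvability results for two linearized heat equations}\label{sec3}

We construct right inverses without imposing initial or boundary conditions. We use two standard facts.
\begin{itemize}
\item \emph{Duality.} If $\|\phi\|_2\le M\|P^*\phi\|_2$ for all smooth compactly supported $\phi$, then $P$ has a linear right inverse of norm at most $M$ on $L^2$, in the sense of distributions.
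\item \emph{Interior regularity} \cite{LSU}. If $w\in L^2$ solves a heat equation with a bounded potential and a right hand side in $L^q$, then $w$ is locally in $W^{2,1}_q$. This space embeds compactly in the space of functions which are continuous together with their spatial gradient.
\end{itemize}
Our potentials, and the derivatives of the logarithms of our weights, are $O(s^{C_0})$. We apply the second fact on parabolic cylinders of radius $s^{-C_0}$, on which the weights vary by a bounded factor. This costs only another power $s^{C_0}$.

\subsection{The equation linearized around the carrier}

We decompose in spherical harmonics and fix an eigenvalue $\sigma\ge0$ of $-\Delta_{\mathbb S}$. All estimates are uniform in $\sigma$. We take $(\theta,t)$ as coordinates on $\mathcal D$. A prime denotes $\partial_\theta$ at fixed $t$, and a dot denotes $\partial_t$ at fixed $\theta$. On a profile $\Psi(\theta,z,t)$ they act as $\partial_\theta+k^{-1}\partial_z$ and $\partial_t-\nu k^{-1}\partial_z$.

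Let $\tilde L=L+\int_{z_s}^z\mathfrak a/(2k)\,dz$, so that $\tilde L-L\in s^{-\delta}\Sy$. Let $\tilde{\mathfrak b}$ be defined as $\mathfrak b$, with $\tilde L$ in place of $L$. This choice of $\tilde L$ removes the first order term in $\theta$. With $J=k^{-2}$,
\begin{equation}\label{normal}
Je^{-\tilde L}(\partial_t-\Delta-V)(e^{\tilde L}u)=J\dot u-Hu+\kappa u,\qquad Hu=u''+\VV u,
\end{equation}
where $\VV=J(V-\tilde{\mathfrak b})$ and $\kappa=J\sigma\varrho^{-2}$. We record that
\begin{equation}\label{rates}
z'=\epsilon hz(1+O(\varsigma)),\quad\dot z=-2\alpha\mu z(1+O(\varsigma)),\quad\dot J=4\alpha\beta\mu J(1+O(\varsigma)),\quad J\mu=\epsilon h^2(1+O(\varsigma)).
\end{equation}
On powers of $z$, on $J$ and on $\kappa$, each prime costs a factor $O(\epsilon h)$ and each dot a factor $O(\mu)$.

\begin{lemma}\label{structure}
The function $\psi=e^{L-\tilde L}U_\theta$ satisfies
$$
\psi=\cos\theta+O(\varsigma),\quad\psi'=-\sin\theta+O(\varsigma),\quad|\dot\psi|+|\dot\psi'|=O(\varsigma\mu),\quad H\psi=O(\varsigma\epsilon h^2).
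$$
Moreover, there is a $\pi$-periodic function $\Gamma(\theta)$ such that
$$
\VV=1+p\epsilon(\Gamma+O(\varsigma)),\qquad\dot\VV=2\alpha^2p\mu\epsilon(\Gamma+O(\varsigma)),
$$
with $-C\ln s\le\Gamma\le1.195$ and $\langle\Gamma\sin^2\theta\rangle=\frac12+O(\varsigma)$.
\end{lemma}

\begin{proof}
The first three bounds follow from Proposition \ref{carrier}. Differentiating \eqref{res} in $\theta$ gives $(\partial_t-\Delta-V)(e^LU_\theta)=e^L\mathcal R_\theta$. That is,
$$
H\psi=J\dot\psi-Je^{L-\tilde L}\mathcal R_\theta\in s^{-\delta}\epsilon h^2\Sy(C^0),
$$
and this identity holds with $\theta$ as an independent variable.

By Taylor's formula, $V\in\ell(L)+pL_0^{p-1}(\Gamma_0+s^{-\delta}\Sy(C^0))$, where
$$
\Gamma_0=\frac12\ln(\sin^2\theta+s^{-2n})+\frac{\sin^2\theta}{\sin^2\theta+s^{-2n}} .
$$
Put $\Gamma=\Gamma_0-2\langle\Gamma_0\cos^2\theta\rangle$. Then $\VV\in\VV_0(z,t)+p\epsilon(\Gamma+s^{-\delta}\Sy(C^0))$ for some $\VV_0$ independent of $\theta$. From the bound on $H\psi$ we get $\psi_{\theta\theta}+\VV\psi\in s^{-\delta}\epsilon\Sy(C^0)$. We multiply by $\cos\theta$ and average. Since $\langle\Gamma\cos^2\theta\rangle=0$, we find $\VV_0-1\in s^{-\delta}\epsilon\Sy$. The formulas for $\VV$ and $\dot\VV$ follow, by \eqref{rates}.

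Finally, $\Gamma_0$ differs in $L^1$ by $O(s^{-n})$ from
$$
1+\ln|\sin\theta|=1-\ln2-\sum_{j\ge1}j^{-1}\cos2j\theta .
$$
This gives $\langle\Gamma\sin^2\theta\rangle=-\langle\Gamma_0\cos2\theta\rangle=\frac12+O(s^{-n})$ and $\Gamma\le\frac12+\ln2+o(1)$.
\end{proof}

The adjoint of \eqref{normal} for the measure $d\theta\,dt$ is
\begin{equation}\label{adj}
\mathcal A\phi=-J\dot\phi-\dot J\phi-H\phi+\kappa\phi .
\end{equation}
Below, $\phi\in C_c^\infty(\mathcal D)$ and $\ff=\mathcal A\phi$. We put $\Xi=\sigma/(p\varrho^2L_0^{p-1})$, so that $\kappa=p\epsilon\,\Xi\,(1+O(\varsigma))$. We treat large and small values of $\Xi$ separately.

\begin{lemma}\label{high}
If $\phi$ is supported in $\{\Xi\ge0.7\}$, then $\displaystyle\iint\mu\kappa\,\phi^2\,d\theta dt\le C\iint k_0^2\,\ff^2\,d\theta dt$.
\end{lemma}

\begin{proof}
Multiplication of \eqref{adj} by $-\dot\phi$ gives
$$
\iint\Big(J\dot\phi^2+\dot J\phi\dot\phi+\tfrac12(\dot\kappa-\dot\VV)\phi^2\Big)=-\iint\ff\dot\phi .
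$$
By \eqref{rates} and $\dot\varrho=-\dot z+O(1)$,
$$
\dot\kappa=4\alpha\mu\big(\beta-z/\varrho+o(1)\big)\kappa\ge1.85\,\alpha\mu\kappa .
$$
By Lemma \ref{structure} and $2\alpha<1$, we have $\dot\VV\le1.2\,\alpha\mu p\epsilon\le1.75\,\alpha\mu\kappa$. Since $\dot J^2/J=O(\epsilon h^2\mu)=o(\mu\kappa)$, Young's inequality concludes the proof.
\end{proof}

For small $\Xi$ this multiplier gives nothing, because of the neutral mode $\psi$ produced by phase shifts. The next lemma, which is the core of the paper, deals with this mode. Let $dm=k_0^{-1}d\theta\,dt$ and $\varpi=\epsilon h^2+\kappa$.

\begin{lemma}\label{low}
If $\phi$ is supported in $\{\Xi\le0.85\}$, then $\displaystyle\int\varpi(\phi^2+\phi'^2)\,dm\le C\int\varpi^{-1}\ff^2\,dm$.
\end{lemma}

\begin{proof}
On the support of $\phi$ we have $\kappa\le0.9\,p\epsilon$ and $\epsilon h^2\le\varpi\le C\epsilon$. Let $F=H\phi$ and $\W=\psi\cos\theta-\psi'\sin\theta=1+O(\varsigma)$. Define $a$ and $b$ by
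$$
\phi=b\psi+a\sin\theta,\qquad\phi'=b\psi'+a\cos\theta .
$$
Equivalently, $\W a=\psi\phi'-\psi'\phi$ and $\W b=\phi\cos\theta-\phi'\sin\theta$. Differentiating, we obtain
\begin{equation}\label{ab}
(\W a)'=\psi F-\phi H\psi,\qquad\W a'=\psi\tilde F,\qquad\W b'=-\sin\theta\,\tilde F,
\end{equation}
where, by Lemma \ref{structure},
$$
\tilde F=F-(\VV-1)a\sin\theta-bH\psi=F-p\epsilon\Gamma a\sin\theta+O(\varsigma)(\epsilon|a|+\epsilon h^2|b|).
$$
We set
$$
\E=\int(\epsilon a^2+\varpi b^2)\,dm,\qquad\F=\int\varpi^{-1}\ff^2\,dm .
$$
It suffices to prove that $\E\le C\F$.

\medskip\noindent\textbf{Step 1: bounds on the derivatives.}
By \eqref{adj}, $J\dot\phi+F=(\kappa-\dot J)\phi-\ff$. Hence $\int\epsilon^{-1}(J\dot\phi+F)^2dm\le C(\E+\F)$. With $\Theta=J/(\epsilon k_0)$, the cross term in this square is
$$
2\iint\Theta\dot\phi F\,d\theta dt=-\iint\big(2\Theta'\dot\phi\phi'+\dot\Theta\phi F+\dot\Theta'\phi\phi'+\Theta\dot\VV\phi^2\big)\,d\theta dt .
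$$
Here $k_0\Theta'=O(hJ)$, $k_0\dot\Theta=O(h^2)$, $k_0\dot\Theta'=O(\epsilon h^3)$ and $k_0\Theta\dot\VV=O(\epsilon h^2\ln s)$. Young's inequality and \eqref{ab} therefore give
\begin{equation}\label{step1}
\int\epsilon^{-1}\big(F^2+J^2\dot\phi^2+a'^2+b'^2\big)\,dm\le(\ln s)^C(\E+\F).
\end{equation}

\medskip\noindent\textbf{Step 2: rules of computation.}
We say that $u$ has \emph{size} $\mathfrak s$, a positive function, if $\int(u/\mathfrak s)^2dm\le(\ln s)^C(\E+\F)$. The definition of $\E$ and \eqref{step1} give the following sizes:
$$
a,\ hb:\ \ \epsilon^{-1/2};\qquad\quad b,\ \phi,\ \phi':\ \ \varpi^{-1/2};\qquad\quad F,\ J\dot\phi,\ a',\ b',\ (hb)':\ \ \epsilon^{1/2}.
$$
The \emph{order} of a quadratic term is the product of the modulus of its coefficient and the sizes of its two factors. We disregard powers of $\ln s$ in orders. By the Cauchy--Schwarz inequality, a term of order $O(\varsigma)$ has an integral which is $o(\E+\F)$, and we call it negligible. We write $\simeq$ for equality up to $o(\E)+O(\F+\sqrt{\E\F})$. In particular, the integrals of $\ff\phi$, $\ff a\sin\theta$ and $\ff hb\sin\theta$ are $\simeq0$.

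Two rules apply to terms of order $O(1)$. First, corrections $O(\varsigma)$ in the coefficient may be dropped. Second, suppose that the term is quadratic in $(a,b)$, and that its coefficient is a periodic function of $\theta$ times powers of $z$ and $\kappa$. Then the periodic function may be replaced by its mean. Indeed, the difference has a periodic primitive, and one integration by parts in $\theta$ produces terms of order $O(\epsilon)$.

\medskip\noindent\textbf{Step 3: for $u=a$ and for $u=hb$,}
\begin{equation}\label{step3}
\int uF\sin\theta\,dm\simeq\frac12\int\kappa ua\,dm .
\end{equation}
We substitute $F=-J\dot\phi-\dot J\phi+\kappa\phi-\ff$. The term $\dot Ju\phi$ has order $O(h)$. The term $\kappa u\phi\sin\theta$ has order $O(1)$ and gives the right hand side of \eqref{step3}. It remains to see that $\int Ju\dot\phi\sin\theta\,dm\simeq0$.

We have $\partial_t(\W a)=\psi\dot\phi'-\psi'\dot\phi+O(\varsigma\mu)(|\phi|+|\phi'|)$. An integration by parts in $\theta$ gives
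$$
\int Ju\,\partial_t(\W a)\,dm\simeq-2\int Ju\psi'\dot\phi\,dm\simeq2\int Ju\dot\phi\sin\theta\,dm .
$$
If $u=a$, an integration by parts in $t$ bounds the left hand side by $C\int J\mu a^2dm$, which is negligible. If $u=hb$, the same operation shows that it is $\simeq-\int Jha\,\partial_t(\W b)\,dm$. Now $\partial_t(\W b)=\dot\phi\cos\theta-\dot\phi'\sin\theta$. After an integration by parts in $\theta$, the last integral is bounded by $C\int h(|a|+|a'|)\,|J\dot\phi|\,dm$, which is negligible. This proves \eqref{step3}. For $u=hb$, the right hand side of \eqref{step3} has order $O(h)$ and is itself negligible.

\medskip\noindent\textbf{Step 4: three identities.}
We multiply \eqref{adj} by $\phi$ and integrate against $dm$. By \eqref{rates}, the two terms with a dot contribute $-\alpha\beta\int\epsilon h^2(1+O(\varsigma))\phi^2dm$. Since $\epsilon h^2a^2$ is negligible, Step 2 yields
\begin{equation}\label{I}
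2\int\phi F\,dm\simeq\int\big(\kappa(a^2+b^2)-\alpha\beta\epsilon h^2b^2\big)\,dm .
\end{equation}

On the other hand, $\phi F=b\psi F+aF\sin\theta$. We use the first identity of \eqref{ab}, in which the term $b\phi H\psi$ is negligible, and integrate by parts. Since $k_0'/k_0=\beta\epsilon h(1+O(\varsigma))$ and $\langle\Gamma\sin^2\theta\rangle=\frac12+O(\varsigma)$,
$$
\int b\psi F\,dm\simeq\int(-\W ab'+\beta\epsilon h\,ab)\,dm\simeq\int\Big(aF\sin\theta-\frac p2\epsilon a^2+\beta\epsilon h\,ab\Big)dm .
$$
Together with \eqref{step3} for $u=a$, this gives
\begin{equation}\label{II}
2\int\phi F\,dm\simeq\int\big((2\kappa-p\epsilon)a^2+2\beta\epsilon h\,ab\big)\,dm .
\end{equation}

Finally we compute $\int hbb'\,dm$ in two ways. Since $h/k_0$ is proportional to $z^{-3\beta}$, an integration by parts shows that it is $\simeq\frac32\beta\int\epsilon h^2b^2dm$. By \eqref{ab} and \eqref{step3} for $u=hb$, it is also $\simeq\frac p2\int\epsilon h\,ab\,dm$. Hence
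\begin{equation}\label{III}
\int\Big(\frac{3\beta}p\epsilon h^2b^2-\epsilon h\,ab\Big)dm\simeq0 .
\end{equation}

\medskip\noindent\textbf{Step 5: conclusion.}
We subtract \eqref{II} from \eqref{I} and add $4\beta$ times \eqref{III}. As $\alpha=2\beta/p$, we obtain
$$
\int\Big((p\epsilon-\kappa)a^2-6\beta\epsilon h\,ab+\Big(\frac{10\beta^2}p\epsilon h^2+\kappa\Big)b^2\Big)dm\simeq0 .
$$
The integrand is at least $c(\epsilon a^2+\varpi b^2)$. Where $\kappa\le p\epsilon/20$, this holds because $0.95\times10>3^2$. Elsewhere, the coefficients of $a^2$ and $b^2$ are both at least $p\epsilon/20$, while that of $ab$ is $O(\epsilon h)$. Thus $c\,\E\le o(\E)+C\F+C\sqrt{\E\F}$, and $\E\le C\F$.
\end{proof}

Let $D_*=\{(x,t):z_s/5<z<\eta,\ 0<t<T\}$.

\begin{prop}\label{inv2}
There is a bounded linear map $S\mapsto w$ from $L^q(D_*)$ to $W^{2,1}_q(D_*)$ such that $(\partial_t-\Delta-V)w=S$ in $D_*$ and
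$$
\big\|e^{-L}(|w|+|\nabla w|)\big\|_\infty\le s^{C_0}\|e^{-L}S\|_q .
$$
The exponent $C_0$ does not depend on $n$.
\end{prop}

\begin{proof}
We show that $\|\phi\|\le s^{C_0}\|\ff\|$ in $L^2(d\theta\,dt)$ for all $\phi\in C_c^\infty(\mathcal D)$. Let $\chi_+$ be a smooth function of $\Xi$, equal to $0$ for $\Xi\le0.7$ and to $1$ for $\Xi\ge0.75$. Let $\chi_-$ be equal to $1$ for $\Xi\le0.8$ and to $0$ for $\Xi\ge0.85$. Then $[\mathcal A,\chi_\pm]\phi=O(\epsilon h)(|\phi|+|\phi'|)$. On $\{0.7\le\Xi\le0.9\}$, the variable $z$ is comparable to a fixed number depending on $s$ and $\sigma$. Hence each of $\epsilon$, $h$, $k_0$ is comparable to a constant there, and $\kappa$, $\varpi$ are comparable to $\epsilon$. Put
$$
X_1=\big\||\phi|+|\phi'|\big\|_{L^2(0.7\le\Xi\le0.75)},\qquad X_2=\|\phi\|_{L^2(0.78\le\Xi\le0.87)} .
$$
Multiplying \eqref{adj} by $\phi$ times the square of a cut-off function of $\Xi$, we get
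$$
\|\phi'\|_{L^2(0.8\le\Xi\le0.85)}\le C(X_2+\|\ff\|).
$$
Lemma \ref{high} applied to $\chi_+\phi$ and Lemma \ref{low} applied to $\chi_-\phi$ now give
$$
X_2\le CX_1+s^{C_0}\|\ff\|,\qquad X_1\le C\varsigma X_2+s^{C_0}\|\ff\| .
$$
Thus $X_1+X_2\le s^{C_0}\|\ff\|$. The same two lemmas then bound $\chi_+\phi$ and $\chi_-\phi$, and hence $\phi$.

By duality and summation over the spherical harmonics, we obtain a right inverse on the shell corresponding to $\mathcal D$, with $\|e^{-L}w\|_2\le s^{C_0}\|e^{-L}S\|_2$. We apply it to $S$ extended by zero and conclude by interior regularity.
\end{proof}

\subsection{The equation in the outer layer}

Let $\zeta=z/z_s$ and $\Phi(\zeta)=2e^{\iota(\zeta-1)}-1$, where $\iota>0$ is so small that $\Phi(4)<4^\alpha$. The function $\Phi(\zeta)-\zeta^\alpha$ is strictly convex and vanishes at $1$. It is therefore positive on $[0,1)$ and negative on $(1,4]$. Let $\zeta_0>0$ be defined by $\Phi(-\zeta_0)=-1/2$, and put $\varphi=s\Phi(\zeta)$. Then
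\begin{equation}\label{order}
\varphi\le-\frac s2\ \text{ for }\zeta\le-\zeta_0,\qquad\varphi\ge L+cs\ \text{ for }\tfrac15\le\zeta\le\tfrac12,\qquad\varphi\le L-cs\ \text{ for }2\le\zeta\le4 .
\end{equation}
We set $\Lambda=\varphi$ for $\zeta\le1/2$ and $\Lambda=\max(\varphi,L)$ for $1/2\le\zeta\le4$, and we define $V_1=\max(\Lambda,0)^p$. This potential is Lipschitz continuous and nondecreasing in $z$, and $V_1+|\partial_tV_1|\le Cs^p$. Let
$$
D=\{(x,t):-\zeta_0-1<\zeta<3,\ 0<t<T\},\qquad M_s=s^{3/2}z_s^{-2}=s^{p-\frac12-2\delta}.
$$

\begin{prop}\label{inv1}
There is a bounded linear map $S\mapsto w$ from $L^q(D)$ to $W_q^{2,1}(D)$ such that $(\partial_t-\Delta-V_1)w=S$ in $D$ and
$$
\|e^{-\varphi}w\|_2\le CM_s^{-1}\|e^{-\varphi}S\|_2,\qquad\big\|e^{-\varphi}(|w|+|\nabla w|)\big\|_\infty\le s^{C_0}\|e^{-\varphi}S\|_q .
$$
\end{prop}

\begin{proof}
Let $\phi(z,t)$ be smooth with compact support in $\{-\zeta_0-2<\zeta<4,\ -1<t<T+1\}$, and let $\xi=\sigma\varrho^{-2}$. We first leave out the term $\mathfrak c\,\partial_z$. The conjugated adjoint operator is then $P_a-P_s$, where
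$$
P_a=-\partial_t+2\varphi_z\partial_z+\varphi_{zz},\qquad P_s=\partial_z^2+\varphi_z^2+V_1-\xi .
$$
Integration by parts gives
$$
-2(P_a\phi,P_s\phi)=\iint4\varphi_{zz}\phi_z^2+\iint\big(4\varphi_z^2\varphi_{zz}+2\varphi_z\partial_zV_1-\partial_tV_1-\partial_z^4\varphi+\xi_t-2\varphi_z\xi_z\big)\phi^2 .
$$
Let $\tau=s/z_s=s^{p/2-\delta}$. Then $\varphi_z$ is comparable to $\tau$ and $\varphi_{zz}$ to $\tau/z_s$, so that $\varphi_z^2\varphi_{zz}\ge cM_s^2$. The term containing $\partial_zV_1$ is nonnegative, and $\partial_tV_1$ and $\partial_z^4\varphi$ are $o(M_s^2)$. The last two terms are bounded by $C\tau\xi$, and
$$
\iint\xi\phi^2\le Cs^p\|\phi\|^2+\|P_s\phi\|\,\|\phi\| .
$$
Since $\tau s^p/M_s^2=s^{1+3\delta-p/2}\to0$, we conclude that
$$
M_s^2\|\phi\|^2+\frac\tau{z_s}\|\phi_z\|^2\le C\|(P_a-P_s)\phi\|^2 .
$$
The omitted term is $O(|\phi_z|+\tau|\phi|)$ and is absorbed by the left hand side. Duality, summation over the spherical harmonics and interior regularity finish the proof.
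\end{proof}

\section{Controllability of the semilinear equation}\label{sec4}

Until the proof of Theorem \ref{main} we fix $u_0\in W^{2,q}(\Omega)\cap H_0^1(\Omega)$. We allow sources distributed in the whole of $\Omega$:
\begin{equation}\label{src}
\partial_ty-\Delta y=G(y)+f\ \text{ in }Q_T,\qquad y=0\ \text{ on }\Sigma_T,\qquad y(\cdot,0)=u_0 .
\end{equation}
Call $f\in L^q(Q_T)$ \emph{admissible} if the solution is bounded in $Q_T$. We use the classical \emph{stability} property, which follows from maximal regularity and Gronwall's lemma: the admissible sources form an open subset of $L^q(Q_T)$, on which $y\in W^{2,1}_q(Q_T)$ depends continuously on $f$.

\subsection{Gluing the carrier to a given solution}

Let $\chi$ be a smooth function of $\zeta$, equal to $0$ for $\zeta\le1/4$ and to $1$ for $\zeta\ge1/2$. Let $\chi_1$ be a smooth function of $\zeta$, equal to $1$ on $[-\zeta_0,2]$ and supported in $(-\zeta_0-1,3)$. Both take values in $[0,1]$.

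\begin{prop}\label{glue}
Let $f$ be admissible. For $s$ large there exist $S_0$ with $\|S_0\|_q\le e^{-s/4}$ and a function $y$ of class $W^{2,1}_q$ on $Q_T\cap\{z<\eta\}$ such that
$$
\partial_ty-\Delta y=G(y)+(1-\chi)f\quad\text{in }Q_T\cap\{z<\eta\},\qquad y=y_0\quad\text{where }\zeta\le-\zeta_0-1 .
$$
Here $y_0$ is the solution of \eqref{src} with source $f+S_0$.
\end{prop}

\begin{proof}
We fix one exponent $C_0\ge p$ which is valid in Propositions \ref{inv2} and \ref{inv1}, and such that $L_0^p\le s^{C_0}$ on $\mathcal D$. We then choose $A$, $B$ and $n$, in this order, so that
$$
p+(A+C_0)\Big(1-\frac2q\Big)<A,\qquad B>4\max(p+A+C_0,\ qC_0),\qquad n>B+2C_0 .
$$
We split $D$ into the three parts $D_0$, $D_1$, $D_2$ where, respectively, $\zeta<-\zeta_0$, $-\zeta_0\le\zeta\le2$ and $\zeta>2$. Let $\mathcal B$ be the closed convex set of all $(S_0,S_1,S_2)\in L^q(D_0)\times L^q(D_1)\times L^q(D_*)$ such that
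$$
\|S_0\|_q\le e^{-s/4},\qquad\|e^{-\varphi}S_1\|_2\le M_s,\qquad\|e^{-\varphi}S_1\|_q\le s^A,\qquad\|e^{-L}S_2\|_q\le s^{-B-C_0}.
$$
These functions are extended by zero. To such a triple we associate the solution $y_0$ of \eqref{src} with source $f+S_0$, the function $w_1$ given by Proposition \ref{inv1} for $S_1$, and the function $w_2$ given by Proposition \ref{inv2} for $S_2$. By stability and these propositions,
\begin{equation}\label{bounds}
\begin{gathered}
|y_0|+|\nabla y_0|\le C,\qquad\|e^{-\varphi}w_1\|_2\le C,\\
|w_1|+|\nabla w_1|\le s^{A+C_0}e^\varphi,\qquad|w_2|+|\nabla w_2|\le s^{-B}e^L .
\end{gathered}
\end{equation}
We put $y_2=Y+w_2$, $\tilde y=(1-\chi)y_0+\chi y_2$ and $y=\tilde y+\chi_1w_1$. We define
\begin{align*}
N&=G(y)-(1-\chi)G(y_0)-\chi G(y_2)-\chi_1V_1w_1-[\partial_t-\Delta,\chi](y_2-y_0)-[\partial_t-\Delta,\chi_1]w_1,\\
N_*&=G(y_2)-Vw_2-(\partial_t-\Delta)Y\qquad\text{on }D_* .
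\end{align*}
The function $N$ vanishes outside $D$. Consider the map
$$
\mathcal T(S_0,S_1,S_2)=\big(1_{D_0}N,\ 1_{D_1}N,\ 1_{D_2}N+N_*\big).
$$
At a fixed point, $(\partial_t-\Delta)y_2=G(y_2)+1_{D_2}N$, and a direct computation shows that $y$ has the required properties. The map $\mathcal T$ is continuous and compact on $\mathcal B$, because it involves only $y_0$, $w_1$, $w_2$ and their spatial gradients. By Schauder's theorem, it suffices to check that $\mathcal T(\mathcal B)\subset\mathcal B$.

Let $\mathcal Z$ be the part of $D_*$ where $|\sin\theta|\le s^{-B/2}$. Since $\theta_t$ is comparable to the large constant $\nu_0$, its measure is at most $Cs^{-B/2}$. Outside $\mathcal Z$, both $|U|$ and $e^{-L}|y_2|$ lie in $[s^{-B/2}/4,\,2]$.

\medskip\noindent\textbf{Estimates on $D_0$ and $D_2$.}
In $D_0\cup D_2$, the function $\chi$ is locally constant. By \eqref{bounds} and the bound $|G'(r)|\le C\ln^p(2+|r|)$, we have $|N|\le s^Ce^\varphi$ there. By \eqref{order}, $|N|\le s^Ce^{-s/2}$ on $D_0$ and $|N|\le s^Ce^{-cs}e^L$ on $D_2$.

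\medskip\noindent\textbf{Estimate of $N_*$.}
We write
$$
N_*=\big(G(Y+w_2)-G(Y)-Vw_2\big)+\big(G(Y)-e^L\mathcal G(L,U)\big)-e^L\mathcal R .
$$
By $\mathbf{(H_p)}$, Proposition \ref{carrier} and the inequality $|U|\ln(1+s^{-2n}U^{-2})\le Cs^{-n}$, the last two terms are $O(s^{C_0-n}e^L)$. For $0\le v\le1$, the difference $G'(Y+vw_2)-V$ is $O(s^{C_0})$ on $\mathcal Z$. Outside $\mathcal Z$ it is $O(s^{C_0-B/2})$, again by $\mathbf{(H_p)}$. Therefore
$$
\|e^{-L}N_*\|_q\le Cs^{C_0-B-B/(2q)}+Cs^{C_0-n}=o(s^{-B-C_0}).
$$

\medskip\noindent\textbf{Estimate on $D_1$.}
Here $N=N_1+N_2$ with $N_1=G(\tilde y+w_1)-G(\tilde y)-V_1w_1$. The term $N_2$ is supported where $1/4\le\zeta\le1/2$, and there $|N_2|\le s^Ce^L\le e^\varphi$ by \eqref{order}. To bound $N_1$ we use two consequences of $\mathbf{(H_p)}$. For $0\le\Lambda\le Cs$ and $0<|r|\le s^Ce^\Lambda$,
\begin{equation}\label{split}
|G'(r)-\Lambda^p|\le Cs^{p-1}\big(1+\big|\ln|r|-\Lambda\big|\big),\qquad|G(r)-\Lambda^pr|\le Cs^{p-1}\big(e^\Lambda+|r|\ln s\big).
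\end{equation}
The second inequality, which is the splitting of \cite{LB26}, uses that $v|\ln v|\le1$ for $0<v\le1$. There are three cases.
\begin{itemize}
\item If $\varphi<0$, then $V_1=0$, $\tilde y=y_0$ and $|w_1|\le s^C$. Thus $|N_1|\le C(\ln s)^p|w_1|$.
\item If $\Lambda=\varphi\ge0$, then $|\tilde y|\le Ce^\varphi$. The second inequality of \eqref{split}, applied to $\tilde y$ and to $\tilde y+w_1$, gives $|N_1|\le Cs^{p-1}\ln s\,(e^\varphi+|w_1|)$.
\item If $\Lambda=L>\varphi$, then $\tilde y=y_2$ and $N_1=w_1\int_0^1(G'(y_2+vw_1)-L^p)\,dv$. Outside $\mathcal Z$ we have $|w_1/y_2|\le s^C$. Since $\int_0^1\big|\ln|1+vr|\big|\,dv\le C+\ln(1+|r|)$ for all real $r$, the first inequality of \eqref{split} gives $|N_1|\le Cs^{p-1}\ln s\,|w_1|$. On $\mathcal Z$ we simply have $|N_1|\le Cs^p|w_1|$.
\end{itemize}
With \eqref{bounds} and $\delta<1/4$, it follows that
$$
\|e^{-\varphi}N\|_{L^2(D_1)}\le Cs^{p-1}\ln s+Cs^{p+A+C_0-B/4}=o(M_s).
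$$
In all cases $|N|\le Cs^p(e^\varphi+|w_1|)$. Interpolating between the $L^2$ and $L^\infty$ bounds of \eqref{bounds}, we get
$$
\|e^{-\varphi}N\|_{L^q(D_1)}\le Cs^{p+(A+C_0)(1-2/q)}=o(s^A).
$$
Hence $\mathcal T(\mathcal B)\subset\mathcal B$ for $s$ large.
\end{proof}

\subsection{Moving the control region}

For an open set $O\subset\Omega$, let $\X(O)$ be the closure in $L^\infty(\Omega)$ of the set of final states $y(\cdot,T)$ of \eqref{src}, over all admissible sources $f\in C_c^\infty(O\times(0,T))$. By stability and density, $\X(O)$ contains the final state of every admissible source that vanishes outside $O\times(0,T)$.

\begin{prop}\label{move}
If $x_0\in O$ and $\overline B(x_0,R_0)\subset\Omega$, then $\X(O\cup B(x_0,R_0))=\X(O)$.
\end{prop}

\begin{proof}
Let $\eta\le R_0/100$ be such that $\overline B(x_0,R_0+\eta)\subset\Omega$. We claim that
\begin{equation}\label{shrink}
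\X\big(O\cup B(x_0,R_0)\big)\subset\X\big(O\cup B(x_0,R_0-\eta/4)\big).
\end{equation}
Let $f$ be smooth, admissible and compactly supported in $(O\cup B(x_0,R_0))\times(0,T)$, and let $\bar y$ be the corresponding solution. We choose the function $R$ equal to $R_0+\eta/2$ on the time support of $f$, and equal to $R_0-\eta/2$ near $t=0$ and $t=T$. Let $y$ and $y_0$ be given by Proposition \ref{glue}. For $s$ large, $(1-\chi)f$ vanishes where $\varrho\le R_0$, so it is supported in $O\times(0,T)$.

Let $\vartheta(\varrho)$ be smooth, equal to $0$ for $\varrho\le R_0-0.4\eta$ and to $1$ for $\varrho\ge R_0-0.3\eta$. Its support lies in $\{z<\eta\}$. The function $\hat y=\vartheta y+(1-\vartheta)y_0$ belongs to $W^{2,1}_q(Q_T)$. It coincides with $y_0$ near $\Sigma_T$, at $t=0$ and at $t=T$. It therefore solves \eqref{src} with an admissible source, and this source equals $(1-\chi)f$ where $\varrho>R_0-0.3\eta$. Hence $y_0(\cdot,T)$ belongs to the right hand side of \eqref{shrink}. As $s\to\infty$, $y_0(\cdot,T)\to\bar y(\cdot,T)$ uniformly, by stability. This proves \eqref{shrink}.

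The admissible values of $\eta$ depend only on the geometry. Applying \eqref{shrink} finitely many times, we reach a ball contained in $O$.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{main}
Assume that $g\in C^1(\R)$ satisfies $\mathbf{(H_p)}$ for some $p>2$. Let $d\ge1$, let $\omega\subset\Omega$ be any non-empty open set, and let $T>0$ and $u_0\in L^\infty(\Omega)$.
\begin{enumerate}
\item[(i)] For every $u_T\in C(\overline\Omega)$ vanishing on $\partial\Omega$ and every $\varepsilon>0$, there exists $f\in C_c^\infty(q_T)$ such that the solution of \eqref{NL} is bounded in $Q_T$ and $\|y(\cdot,T)-u_T\|_\infty\le\varepsilon$.
\item[(ii)] Let $y^\star\in L^\infty(Q_T)$ be a solution of \eqref{NL} for some initial datum and some control $f^\star\in L^\infty(q_T)$. Then there exists $f\in L^\infty(q_T)$ such that the solution of \eqref{NL} starting from $u_0$ is bounded in $Q_T$ and $y(\cdot,T)=y^\star(\cdot,T)$.
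\end{enumerate}
In particular, if $g(0)=0$, then \eqref{NL} is null controllable in every time.
\end{theorem}

\begin{proof}
(i) After a short free evolution we may assume that $u_0\in W^{2,q}(\Omega)\cap H_0^1(\Omega)$. By density we may assume that $u_T\in C_c^\infty(\Omega)$. The function $(1-t/T)u_0+(t/T)u_T$ solves \eqref{src} with a source in $L^q(Q_T)$. Hence $u_T\in\X(\Omega)$.

Consider the open sets obtained from $\omega$ by adding, finitely many times, a ball with closure in $\Omega$ and with center in the set already built. By Proposition \ref{move}, each such set $O$ satisfies $\X(O)=\X(\omega)$. This family is stable under finite unions. Its union is open and closed in $\Omega$, so it equals $\Omega$. Every compact subset of $\Omega$ is thus contained in one of these sets, and $\X(\Omega)=\X(\omega)$.

(ii) By (i), we can bring $y(\cdot,T/2)$ as close as we wish to $y^\star(\cdot,T/2)$ in $L^\infty(\Omega)$. It remains to apply the classical local controllability result on $(T/2,T)$, see \cite{FI,FCZ}, whose proof we recall. For $\|w\|_\infty\le1$, the potentials $\int_0^1g'(y^\star+vw)\,dv$ are uniformly bounded. By \cite[Theorem 3.1]{FCZ}, the corresponding linear heat equations have null controls whose $L^\infty$ norm is at most a fixed multiple of the $L^2$ norm of the initial datum. If $\|(y-y^\star)(\cdot,T/2)\|_\infty$ is small, the controlled states stay in the unit ball of $L^\infty$. Kakutani's theorem then provides a bounded control $f-f^\star$ which drives $y-y^\star$ to zero.
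\end{proof}

Combining Theorems \ref{known} and \ref{main} with the linear case $K=0$ \cite{FI}, we obtain the complete picture for the model family.

\begin{coro}\label{class}
Let $\partial\Omega$ be smooth, $\Omega\setminus\overline\omega\ne\emptyset$, $p>1$ and $g(r)=Kr\ln^p(2+|r|)$. Then \eqref{NL} is null controllable in every time if and only if $K\le0$ or $p\le2$.
\end{coro}

\section{Comments}\label{sec5}

\paragraph{Role of the sign.}
The wave number of the carrier is determined by $k^2\approx\ell(L)$. This requires $G(r)/r>0$ for large $r$ of both signs. Neither the dissipative case $K>0$ nor the even function of \cite{FCZ} has this property, so Theorem \ref{main} is consistent with the known counterexamples. It shows that these counterexamples cannot be explained by the growth of $|g|$ alone.

\paragraph{Why two linear estimates are needed.}
Proposition \ref{inv1} gains a factor $s^{3/2}z_s^{-2}$, which has to beat a remainder of size $s^{p-1}\ln s$. For large $p$ this is possible only in a layer whose thickness tends to $0$. The carrier crosses the remaining distance, which is of order one. Around the carrier we lose a power of $s$. This loss is harmless, because the errors coming from the layer are exponentially small compared with $e^L$, by \eqref{order}.

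\paragraph{Boundary conditions.}
The carrier and both linear estimates are supported away from $\partial\Omega$. The boundary condition enters only through the regularity and stability of \eqref{src} and through local controllability.

\paragraph{Constructive aspects.}
The carrier is obtained by finitely many explicit iterations. The right inverses of Section \ref{sec3} are given by linear variational problems of the kind used in \cite{LM}. However, the last step relies on Schauder's theorem. Unlike \cite{LM,ELM}, we do not obtain a convergent algorithm, and we do not estimate the cost of the control.

\section{Conclusions}\label{sec6}

For sources $\lambda y\ln^p(2+|y|)$ with $\lambda>0$, a control acting in an arbitrarily small region can always prevent blow-up and drive the state to rest in an arbitrarily short time, whatever the exponent $p$ and the dimension. The threshold $p=2$ therefore concerns only the dissipative sign within the family \eqref{model}.

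Our proof does not cover power sources. It uses that, at amplitude $e^L$, the nonlinearity differs from a linear term by a relative amount $1/L$. This is what makes the ranges of validity of Propositions \ref{inv2} and \ref{inv1} overlap. To treat faster growth along these lines, one would need an exact description of the layer where the oscillations disappear. It would also be interesting to know whether the controls of Theorem \ref{main} can be computed by a least-squares method initialized with the carrier.

\end{document}
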